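\documentclass[leqno]{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[algo2e,ruled,noend,noline]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\one}{\mathbf 1}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\slack}{\operatorname{sl}}

\title{Single-Sample Prophet Inequalities via Resampling the Past}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study single-sample prophet inequalities (SSPIs) for matching and allocation, under an arrival order that is fixed in advance but need not be known. For maximum-weight matching with edge arrivals in general graphs, Caramanis et al.\ proved a competitive ratio of $16$, and the best known ratio was $11.66$. We obtain the ratio $3$, and $3+\varepsilon$ in polynomial time. We also show that $3$ is not optimal. For matching with vertex arrivals in general graphs and for XOS combinatorial auctions, we obtain the ratio $2$. This is optimal even when the distributions are known, and it improves on $5.83$ for bipartite matching and $10.4$ for XOS buyers. The result for edge arrivals extends to the ratio $k+1$ for $k$-matchoids of representable matroids. All of our algorithms rest on one step: before each decision, they choose afresh, for every past element, whether to use its sample or its reward.
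\end{abstract}

\section{Introduction}

In a prophet inequality problem, elements with independent random rewards arrive one at a time, and an algorithm must decide on the spot which of them to keep. It is \emph{$\alpha$-competitive} if its expected reward is at least $1/\alpha$ times the expected reward of the best feasible solution in hindsight. If one element may be kept and the distributions are known, the best possible ratio is $2$ \cite{KS}. The same ratio is attainable for matroids \cite{KW}, for combinatorial auctions with XOS buyers \cite{FGL}, and for matching with vertex arrivals \cite{EFGT}. For matching with edge arrivals, the ratio $3$ and slightly better constants are known \cite{GW,EFGT,MMG}.

Azar, Kleinberg and Weinberg \cite{AKW} asked what remains of these results when the algorithm has only one sample from each distribution. Nothing is lost for a single choice \cite{RWW} or, as shown very recently, for a matroid \cite{ABH}. For matchings and auctions a wide gap has persisted. Caramanis et al.\ \cite{CDF} set thresholds by running the greedy algorithm on the samples. They obtained the ratios $16$ for edge arrivals, $8$ for bipartite vertex arrivals, and $24$ for budget-additive buyers. Kaplan, Naori and Raz \cite{KNR} obtained $11.66$ and $5.83$ for the first two problems. D\"utting et al.\ \cite{DKLRS} gave the first constant ratio for XOS buyers, which Chawla and Dang \cite{CD1} lowered to $10.4$.

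Is this gap the price of having a single sample? We show that, for a fixed arrival order, it is not. The gap closes for vertex arrivals and XOS buyers, and it nearly closes for edge arrivals.

\subsection{A Framework Based on Resampling}

With known distributions there is a standard recipe \cite{Alaei,EFGT}. An arriving element is \emph{proposed} if it belongs to the optimum of an instance in which all other rewards are freshly drawn. An online contention resolution scheme then accepts each proposal with the same probability $c$. With one sample there are no fresh draws. Reusing the sample correlates the proposals, and given the sample, the expected number of proposals that compete for one resource can be large.

However, every element that has already arrived comes with \emph{two} exchangeable draws, its sample and its reward. Our algorithms use this as follows.
\begin{itemize}
\item \emph{Proposal step.} Give the arriving element its reward, each future element its sample, and each past element one of its two draws, chosen by a new fair coin. Propose the arriving element if it belongs to the optimum of this hybrid instance.
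\item \emph{Acceptance step.} Compute the probability that the proposal is still feasible, averaged over all ways of deciding which past draws were the samples. If it is feasible in the actual run, accept it with probability $c$ divided by that average.
\end{itemize}
For the analysis of step $t$, we condition on the unordered pairs of draws of the past elements and on the samples of the others. Then all earlier hybrid instances have \emph{the same distribution}. So the earlier proposals have the marginals of a single random feasible solution, and each resource was requested at most once in expectation. The current proposal is conditionally independent of them. These two facts are all that the basic contention resolution argument needs.

The two-draw viewpoint comes from \cite{RWW,CCES,CDF}, and the acceptance rule from \cite{Alaei,EFGT}. Conditioning backwards in time is in the spirit of the secretary algorithm of Kesselheim et al.\ \cite{KRTV}. The closest precursor of our hybrid instances is due to Chawla and Dang \cite{CD1,CD2}. They set aside two additional samples per buyer and form synthetic instances by choosing between them at random. We use no additional samples and resample only the past. This asymmetry is what makes the load bound exact.

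\subsection{New and Improved Single-Sample Prophet Inequalities}

\paragraph{Matching with edge arrivals} In Section~\ref{sec:edge} we give a $3$-competitive SSPI for general graphs (Theorem~\ref{thm:three}), and a $(3+\varepsilon)$-competitive one that runs in polynomial time for fixed $\varepsilon$ (Theorem~\ref{thm:poly}). It is natural to guess that $3$ is the limit for one sample. Theorem~\ref{thm:below} refutes this with the ratio $3/(1+10^{-5})$.

\paragraph{Matching with vertex arrivals} In Section~\ref{sec:vertex} we obtain the optimal ratio $2$ in expected polynomial time. The graph need not be bipartite, and the edge weights revealed by one vertex may be arbitrarily correlated.

\paragraph{Combinatorial auctions} In Section~\ref{sec:xos} we obtain the optimal ratio $2$ for XOS buyers, in expected polynomial time with demand queries. This includes all submodular buyers, and in particular budget-additive ones.

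\paragraph{Matchoids} In Section~\ref{sec:matchoid} we obtain the ratio $k+1$ for $k$-matchoids of representable matroids. Examples are matchings in hypergraphs of rank $k$, intersections of $k$ representable matroids, and, with $k=2$, $b$-matchings.

\medskip
Table~\ref{tab} compares these bounds with earlier work. All of our algorithms are \emph{pointwise} SSPIs in the sense of \cite{CDF}: the guarantees hold when an adversary chooses the two draws of each element and a fair coin decides which is the sample.

\begin{table}[t]
\centering
\begin{tabular}{lccc}
\toprule
Setting & \cite{CDF} & Previous best & This paper\\
\midrule
General matching, edge arrivals & $16$ & $11.66$ \cite{KNR} & $<3$\\
\quad in polynomial time & $16$ & $11.66$ \cite{KNR} & $3+\varepsilon$\\
Bipartite matching, vertex arrivals & $8$ & $5.83$ \cite{KNR} & $2$ (optimal)\\
General matching, vertex arrivals & $16^*$ & $11.66^*$ \cite{KNR} & $2$ (optimal)\\
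Budget-additive buyers & $24$ & $10.4$ \cite{CD1} & $2$ (optimal)\\
XOS buyers & -- & $10.4$ \cite{CD1} & $2$ (optimal)\\
Representable $k$-matchoids & -- & $2$ for $k=1$ \cite{ABH} & $k+1$\\
\bottomrule
\end{tabular}
\caption{Single-sample ratios for a fixed arrival order. Starred entries are inherited from edge arrivals and need independent edge weights.}
\label{tab}
\end{table}

\subsection{Limitations}

The arrival order is arbitrary and may be unknown, but it must be chosen independently of the samples, the rewards and the algorithm's coins. This is also the model of \cite{ABH}. The guarantees of \cite{CDF} hold against a stronger, almighty adversary, who chooses the order after seeing the realizations. We do not improve the bounds for that adversary. Our algorithms also use the numerical weights rather than only comparisons, and we make no claim about truthfulness.

We do not determine the optimal ratio for edge arrivals. To our knowledge it is open even for known distributions, where it lies between $7/3$ \cite{CCFPW} and $1/0.344\approx2.91$ \cite{MMG}. The algorithms of Theorems~\ref{thm:three}, \ref{thm:below} and~\ref{thm:matchoid} are not claimed to be efficient.

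\subsection{Further Related Work}

Contention resolution with known distributions is studied for bipartite matchings in \cite{ANN} and for matchoids in \cite{MNV}. Dughmi, Livanos and Nuti \cite{DLN} show that one sample does not yield a $1/2$-balanced online contention resolution scheme, even for one item. This does not conflict with our results, since we only resolve contention among the proposals of a known offline rule. Constant single-sample ratios are known for subadditive buyers \cite{CD2} and for matroids against an almighty adversary \cite{OAI}. For truthful auctions with few samples, see \cite{DKLRS,RS}.

\section{Edge Arrivals in General Graphs}\label{sec:edge}

We are given a loopless graph, possibly with parallel edges. For the analysis, number the edges $e_1,\dots,e_n$ in order of arrival. Edge $e_t$ has a reward $r_t$ and a sample $s_t$, both drawn from an unknown distribution $D_t$ on the nonnegative reals with finite mean. All $2n$ draws are independent. The algorithm sees the graph and the samples at the start. At time $t$ it sees $e_t$ and $r_t$, and irrevocably decides whether to add $e_t$ to its matching $M$. We write $w(M)$ for the total reward of $M$, and $\opt$ for the largest total reward of a matching.

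\subsection{Main algorithm and analysis}

\paragraph{Equivalent two-draw process}
Draw $a_{t,0},a_{t,1}$ independently from $D_t$, draw $\sigma\in\{0,1\}^n$ uniformly, and put
\[
s_t=a_{t,\sigma_t},\qquad r_t=a_{t,1-\sigma_t}.
\]
This gives the right joint distribution. \emph{From now on, all pairs $(a_{t,0},a_{t,1})$ are fixed}, and probabilities refer to $\sigma$ and the algorithm's coins. At time $t$ the algorithm has seen both draws of $e_1,\dots,e_t$. We may assume that it knows $\sigma_1,\dots,\sigma_t$, since it can assign the labels $0$ and $1$ itself with a fair coin.

For $\tau\in\{0,1\}^n$, let $X(\tau)$ be a maximum-weight matching for the weights $(a_{t,\tau_t})_t$. Ties are broken by a fixed rule that looks only at the graph and these weights. Since $\sigma$ and its complement have the same distribution,
\begin{equation}\label{eq:opt}
\E\Big[\sum_{t:\,e_t\in X(\sigma)}a_{t,\sigma_t}\Big]=\E[\opt].
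\end{equation}
The \emph{hybrid} at time $t$ is
\[
\tau^t=(\rho^t_1,\dots,\rho^t_{t-1},\ 1-\sigma_t,\ \sigma_{t+1},\dots,\sigma_n),
\]
where the $\rho^t_\ell$ are new fair bits. The algorithm can compute $X(\tau^t)$ at time $t$, because on future edges the hybrid uses only samples. We say that $e_t$ is \emph{proposed} if $e_t\in X(\tau^t)$.

Write $\sigma_{\ge t}=(\sigma_t,\dots,\sigma_n)$, which is empty for $t=n+1$. The next lemma is used in every section.

\begin{lemma}[Resampling]\label{lem:res}\leavevmode
\begin{enumerate}
\item[(i)] Given $\sigma_{\ge t}$, the hybrid $\tau^t$ is independent of the run of the algorithm before time $t$.
\item[(ii)] Let $\ell<t\le n+1$. If a random variable $Z$ and a function $\varphi$ satisfy $\E[Z\mid\sigma_{\ge\ell}]=\E[\varphi(\tau^\ell)\mid\sigma_{\ge\ell}]$, then
\[
\E[Z\mid\sigma_{\ge t}]=\E[\varphi(\sigma)\mid\sigma_{\ge t}].
\]
The same holds with both equalities replaced by $\le$, or both by $\ge$.
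\end{enumerate}
\end{lemma}
\begin{proof}
Given $\sigma_{\ge t}$, the hybrid $\tau^t$ is a function of the new bits $\rho^t$, which proves (i). For (ii), the tower property gives $\E[Z\mid\sigma_{\ge t}]=\E[\varphi(\tau^\ell)\mid\sigma_{\ge t}]$. The first $t-1$ coordinates of $\tau^\ell$ are $\rho^\ell_1,\dots,\rho^\ell_{\ell-1},1-\sigma_\ell,\sigma_{\ell+1},\dots,\sigma_{t-1}$. These are independent fair bits, independent of $\sigma_{\ge t}$. The remaining coordinates equal $\sigma_{\ge t}$. So, given $\sigma_{\ge t}$, the vectors $\tau^\ell$ and $\sigma$ have the same distribution. The inequalities follow in the same way.
\end{proof}

A \emph{view at time $t$} is a possible value $h$ of $\sigma_{\ge t}$, and $\Prb_h$ denotes probability conditioned on $\sigma_{\ge t}=h$. Let $M_t$ be the algorithm's matching just before time $t$. For a view $h$ at time $t$, define
\[
q^h(u,v)=\Prb_h(u\text{ and }v\text{ are both free in }M_t).
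\]
Our algorithm is Algorithm~\ref{alg:edge}. Its decisions before time $t$ use the edges $e_t,\dots,e_n$ only through their samples. Hence $q^h$ is determined by the pairs of $e_1,\dots,e_{t-1}$ and by $s_t,\dots,s_n$. The algorithm can compute it recursively, by enumerating $\sigma_1,\dots,\sigma_{t-1}$ and the outcomes of its earlier coins. It does not need to know the order of the future edges.

\begin{algorithm2e}[t]
\DontPrintSemicolon
\caption{Matching with edge arrivals, with parameter $c$}\label{alg:edge}
Set $M=\emptyset$\;
\For{each arriving edge $e_t=\{u,v\}$}{
 Draw the hybrid $\tau^t$ and compute $X(\tau^t)$\;
 \If{$e_t\in X(\tau^t)$ and $u,v$ are free in $M$}{
  Add $e_t$ to $M$ with probability $\min\{1,\,c/q^h(u,v)\}$, where $h=\sigma_{\ge t}$\;
 }
}
\Return $M$
\end{algorithm2e}

\paragraph{Correctness and competitive analysis}
An edge is added only when its endpoints are free, so $M$ is a matching. For a view $h$ at time $t$, define a vector $x^h$ on the edges by
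\[
x^h_{e_\ell}=\Prb_h(e_\ell\in X(\sigma))\quad(\ell<t),\qquad x^h_{e_\ell}=0\quad(\ell\ge t).
\]
The \emph{load} $p^h_u$ of a vertex $u$ is the sum of $x^h$ over the edges at $u$. Since $X(\sigma)$ is a matching, $p^h_u\le1$.

\begin{definition}
The parameter $c$ is \emph{valid before time $t$} if $q^h(u,v)\ge c$ for every $\ell<t$ and every view $h$ at time $\ell$, where $\{u,v\}$ are the endpoints of $e_\ell$.
\end{definition}

\begin{lemma}\label{lem:marg}
If $c$ is valid before time $t$, then $\Prb_h(u\text{ is matched in }M_t)=c\,p^h_u$ for every view $h$ at time $t$ and every vertex $u$. If $c$ is valid before time $n+1$, then $\E[w(M)]=c\,\E[\opt]$.
\end{lemma}
\begin{proof}
Let $\ell<t$. By Lemma~\ref{lem:res}(i), given $\sigma_{\ge\ell}$, whether $e_\ell$ is proposed is independent of $M_\ell$. Its endpoints are free with some probability $q\ge c$, and the final coin has bias $c/q$. Hence
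\[
\Prb(e_\ell\in M\mid\sigma_{\ge\ell})=c\,\Prb(e_\ell\in X(\tau^\ell)\mid\sigma_{\ge\ell}).
\]
Lemma~\ref{lem:res}(ii) gives $\Prb_h(e_\ell\in M)=c\,x^h_{e_\ell}$. Summing over the edges at $u$ proves the first claim.

The reward $r_\ell=a_{\ell,\tau^\ell_\ell}$ is determined by $\sigma_\ell$. So Lemma~\ref{lem:res}(ii) also applies to $Z=r_\ell\one[e_\ell\in M]$ and $\varphi(\tau)=c\,a_{\ell,\tau_\ell}\one[e_\ell\in X(\tau)]$, with $t=n+1$. Summing over $\ell$ and using \eqref{eq:opt} proves the second claim.
\end{proof}

\begin{theorem}\label{thm:three}
For maximum-weight matching with edge arrivals in a general graph, Algorithm~\ref{alg:edge} with $c=1/3$ satisfies $3\,\E[w(M)]=\E[\opt]$.
\end{theorem}
\begin{proof}
The parameter is vacuously valid before time $1$. If it is valid before time $t$, then Lemma~\ref{lem:marg} and a union bound give
\[
q^h(u,v)\ge1-c\,p^h_u-c\,p^h_v\ge1-2c=c
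\]
for every view $h$ at time $t$. So it is valid before time $t+1$. The theorem follows by induction and Lemma~\ref{lem:marg}.
\end{proof}

\subsection{A polynomial-time variant}

Estimating $q^h$ by simulation would require Algorithm~\ref{alg:edge} to call itself to depth $n$. We avoid this by using a constant number of algorithms, each of which simulates only its predecessors.

Fix an integer $K\ge1$ and define $A_1,\dots,A_{3K}$ in this order. A \emph{replay} of $A_i$ at time $t$ is a simulated run of $A_i$ on $e_1,\dots,e_{t-1}$, with new coins and with $\sigma_1,\dots,\sigma_{t-1}$ replaced by new fair bits. It uses only information available at time $t$.

Algorithm $A_j$ keeps its own matching and treats $e_t$ as follows. If $e_t$ is not proposed, or one of its endpoints is matched, it rejects $e_t$. Otherwise it performs one replay of each of $A_1,\dots,A_{j-1}$. It accepts $e_t$ if fewer than $K$ of these replays leave both endpoints of $e_t$ free. The final algorithm chooses $j\in\{1,\dots,3K\}$ uniformly at the start and runs $A_j$.

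\begin{lemma}\label{lem:layers}
For every $t$ and every view $h$ at time $t$,
\[
\Big(K-\tfrac12\sqrt K\Big)\Prb_h(e_t\text{ is proposed})\le\sum_{j=1}^{3K}\Prb_h(A_j\text{ accepts }e_t)\le K\,\Prb_h(e_t\text{ is proposed}).
\]
\end{lemma}
\begin{proof}
Let $q_j$ be the $\Prb_h$-probability that both endpoints of $e_t$ are free in the matching of $A_j$ just before time $t$. Let $F_1,\dots,F_{3K}$ be independent Bernoulli variables with means $q_j$, and let $F$ be their sum. Under $\Prb_h$, the proposal, the current matching and the replays are independent, and a replay of $A_i$ leaves both endpoints free with probability $q_i$. So the sum in the lemma equals $\Prb_h(e_t\text{ is proposed})$ times
\[
\sum_j q_j\,\Prb(F_1+\dots+F_{j-1}<K)=\E\sum_jF_j\one[F_1+\dots+F_{j-1}<K]=\E\min\{K,F\}.
\]
This proves the upper bound at all times.

Apply the upper bound to the earlier edges and use Lemma~\ref{lem:res}(ii). For each vertex $u$, we get
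\[
\sum_j\Prb_h(A_j\text{ matches }u\text{ before time }t)\le Kp^h_u\le K.
\]
Hence $\E F=\sum_jq_j\ge3K-2K=K$. Thin the $F_j$ independently to obtain a sum $F'\le F$ with mean exactly $K$. Its variance is at most $K$, so
\[
K-\E\min\{K,F\}\le\E(K-F')^+=\tfrac12\E|F'-K|\le\tfrac12\sqrt K.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:poly}
For every $K\ge1$, there is an SSPI for matching with edge arrivals that satisfies
\[
\E[w(M)]\ge\frac13\Big(1-\frac1{2\sqrt K}\Big)\E[\opt]
\]
and computes at most $(n+1)^{3K}$ maximum-weight matchings. In particular, for every fixed $\varepsilon>0$, the ratio $3+\varepsilon$ is attainable in polynomial time.
\end{theorem}
\begin{proof}
Divide the lower bound of Lemma~\ref{lem:layers} by $3K$, and sum the rewards as in Lemma~\ref{lem:marg}. If $A_j$ computes at most $T_j$ matchings, we can take $T_j=n(1+\sum_{i<j}T_i)$. Then $1+\sum_{i\le j}T_i=(n+1)^j$.
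\end{proof}

\subsection{The ratio 3 is not optimal}

The union bound in Theorem~\ref{thm:three} is wasteful when both endpoints can be matched at once. With known distributions, this is how \cite{EFGT,MMG} get below $3$. Their arguments use independence between proposals, which we do not have. We use instead inequalities that are affine in $x^h$, since these survive averaging over views.

In this subsection $c=(1+10^{-5})/3$. We assume that $c$ is valid before some time $T$, and all statements concern views at times up to $T$. For a view at time $t$ and distinct vertices $u,v$, let
\[
m(u,v)=\Prb_h(u,v\text{ are both matched in }M_t),\qquad
\bar m(u,v)=\Prb_h(u\text{ is matched and }v\text{ is free in }M_t),
\]
and let $x_{uv}$ be the total $x^h$-mass of the edges joining $u$ and $v$. We drop the superscript when the view is clear. By Lemma~\ref{lem:marg}, $\bar m(u,v)=cp_u-m(u,v)$.

\paragraph{The induction step}
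A view $h$ at time $t+1$ has two \emph{parents} at time $t$, namely $(0,h)$ and $(1,h)$. For a parent $g$, write $\bar g$ for the other one. Put $e=e_t$ and $\alpha^g=\Prb_g(e\in X(\sigma))$. Then $x^g+\alpha^g\one_e$ has load at most $1$ at every vertex, and
\begin{equation}\label{eq:avg}
x^h=\tfrac12\sum_g\big(x^g+\alpha^g\one_e\big).
\end{equation}
Under $\Prb_g$, the edge $e$ is proposed with probability $\alpha^{\bar g}$. When working in a parent $g$, we write $\alpha=\alpha^{\bar g}$, and we write $m^+$ for the $\Prb_g$-probability that the two vertices in question are both matched after $e$ is processed.

Let $L$ be an affine function of $x$, with coefficient $L_e$ on $x_e$. The value of $m$ at $h$ is the average of $m^+$ over the two parents. By \eqref{eq:avg}, $L(x^h)$ is the average of $L(x^g)+L_e\alpha$, because exchanging the two values of $\alpha$ does not change their sum. So \emph{an inequality between $m^+$ and $L(x^g)+L_e\alpha$ that holds in both parents gives the same inequality between $m$ and $L$ at $h$}.

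The three bounds below are proved in this way. At time $1$ they are trivial, since $x=0$ and $m=0$. We start with an upper bound on $m$.

\begin{lemma}\label{lem:upper}
For distinct $u,z$, we have $m(u,z)\le c^2(p_u+p_z)+c(1-2c)x_{uz}$. Consequently,
\begin{equation}\label{eq:mbar}
\bar m(u,z)\ge0.11\,(1-x_{uz})-0.23\,(1-p_u).
\end{equation}
\end{lemma}
\begin{proof}
Let $L$ be the claimed upper bound, and work in a parent. If $e$ avoids $u$ and $z$, then $m^+=m$ and $L_e=0$. If $e$ joins $u$ and $z$, then $m^+=m+c\alpha$ and $L_e=c$. By symmetry, it remains to treat $e=\{u,y\}$ with $y\ne z$, where $L_e=c^2$.

Let $q=q(u,y)$ and $\beta=c\alpha/q\le1$. The probability that $z$ is matched while $u$ and $y$ are free is at most $cp_z-m$. Therefore
\[
m^+\le(1-\beta)m+\beta cp_z\le L+\beta(cp_z-L).
\]
Moreover,
\[
cp_z-L\le c(1-c)p_z-c^2p_u\le c(1-c-cp_u)\le cq,
\]
where the last step is the union bound. Thus $m^+\le L+c^2\alpha$, as required.

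Finally, since $p_z\le1$,
\[
\bar m(u,z)\ge cp_u-L\ge c(1-2c)(1-x_{uz})-c(1-c)(1-p_u).
\]
This gives \eqref{eq:mbar}, because $c(1-2c)\ge0.11$ and $c(1-c)\le0.23$.
\end{proof}

The next lemma turns a lower bound on $\bar m$ into growth of $m$.

\begin{lemma}\label{lem:gain}
Let $e=\{v,y\}$ with $u\notin e$, and let $\lambda,\eta>0$. Suppose that in a parent we have $m(u,v)\ge L$ for a number $L\le\lambda\eta$, and $\bar m(u,y)\ge\lambda(3+\eta)$. Then $m^+(u,v)\ge L+\lambda\alpha$.
\end{lemma}
\begin{proof}
Put $N=\lambda(3+\eta)$ and $m=m(u,v)$. The probability that $u$ is matched while $v$ and $y$ are free is at least $N-m$. On this event, a proposal of $e$ is accepted with probability $c/q(v,y)\ge c$. Hence
\[
m^+\ge(1-c\alpha)m+c\alpha N\ge L+c\alpha(N-L)\ge L+3c\lambda\alpha\ge L+\lambda\alpha.\qedhere
\]
\end{proof}

The bound \eqref{eq:mbar} is useless when most of the load of $u$ goes to one neighbor $z$. We treat that situation first.

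\begin{lemma}\label{lem:dominant}
For distinct $u,v,z$, put $\xi=x_{uz}$ and $\zeta=p_v-x_{vz}$. Then
\[
m(u,v)\ge0.005\,\big(0.2-(1-\xi)-(1-\zeta)\big).
\]
\end{lemma}
\begin{proof}
Let $L$ be the right-hand side, and note that $L\le0.005\cdot0.2$ in every view. If $L(x^h)\le0$, there is nothing to prove. So assume that $\xi,\zeta>0.8$ at $h$. If $L_e=0$, use $m^+\ge m$. If $e$ joins $u$ and $v$, then $m^+=m+c\alpha$ and $L_e=0.005\le c$. Two cases remain, both with $L_e=0.005$.

\emph{Case 1: $e=\{v,y\}$ with $y\notin\{u,z\}$.} The value of $\xi$ at $h$ is the average of its values at the parents, so $p_u\ge\xi\ge0.6$ in both parents. There we have $1-x_{uy}\ge\xi+(1-p_u)$, and \eqref{eq:mbar} gives
\[
\bar m(u,y)\ge0.11\,\xi-0.12\,(1-p_u)\ge0.018.
\]

\emph{Case 2: $e=\{u,z\}$.} Now $p_v\ge\zeta\ge0.6$ in both parents, and $1-x_{vz}=\zeta+(1-p_v)$. The same calculation gives $\bar m(v,z)\ge0.018$.

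Since $0.018\ge0.005\cdot3.2$, Lemma~\ref{lem:gain} applies with $\lambda=0.005$ and $\eta=0.2$. In Case 2 the roles of $u$ and $v$ are exchanged.
\end{proof}

\begin{lemma}\label{lem:lower}
For distinct $u,v$, put $d=2-p_u-p_v$. Then $m(u,v)\ge0.001\,(0.01-d)$.
\end{lemma}
\begin{proof}
Let $L$ be the right-hand side, so that $L\le10^{-5}$ in every view. We may assume that $d<0.01$ at $h$. An edge avoiding $u$ and $v$ has $L_e=0$. An edge joining them has $L_e=0.002\le c$ and $m^+=m+c\alpha$. By symmetry, it remains to treat $e=\{v,z\}$ with $z\ne u$. By \eqref{eq:avg}, both parents $g$ satisfy
\[
(1-p_u)+(1-p_v-\alpha^g)\le0.02,
\]
and both terms on the left are nonnegative.

Suppose that $x_{uz}\ge0.92$ in some parent $g$. The load at $z$ forces $x_{vz}+\alpha^g\le0.08$. In the notation of Lemma~\ref{lem:dominant},
\[
(1-\xi)+(1-\zeta)=(1-x_{uz})+(1-p_v-\alpha^g)+(x_{vz}+\alpha^g)\le0.18.
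\]
Hence $m(u,v)\ge10^{-4}$ in that parent, and $m(u,v)\ge\frac12\cdot10^{-4}\ge L$ at $h$.

Otherwise, \eqref{eq:mbar} gives $\bar m(u,z)\ge0.11\cdot0.08-0.23\cdot0.02=0.0042$ in both parents. Since $0.0042\ge0.001\cdot3.01$, Lemma~\ref{lem:gain} applies with $\lambda=0.001$ and $\eta=0.01$.
\end{proof}

\begin{theorem}\label{thm:below}
For maximum-weight matching with edge arrivals in a general graph, Algorithm~\ref{alg:edge} with $c=(1+10^{-5})/3$ satisfies $\E[w(M)]=c\,\E[\opt]$. In particular, the optimal single-sample ratio is strictly less than $3$.
\end{theorem}
\begin{proof}
Suppose that $c$ is valid before time $T$. For every view at time $T$, inclusion--exclusion and Lemmas~\ref{lem:marg} and~\ref{lem:lower} give
\[
q(u,v)=1-c(2-d)+m(u,v)\ge1-2c+10^{-5}+(c-0.001)d\ge c.
\]
So $c$ is valid before time $T+1$. Conclude by induction and Lemma~\ref{lem:marg}.
\end{proof}

\section{Vertex Arrivals in General Graphs}\label{sec:vertex}

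Now the vertices $1,\dots,n$ arrive in this order. Vertex $t$ reveals the rewards of the set $B_t$ of edges that join it to earlier vertices. It may be matched along one of these edges at once, or be left for later vertices. The reward vector of $B_t$ is drawn from an arbitrary distribution $D_t$, independently for different $t$. The algorithm has one sample of each vector. Bipartite matching with offline items is the case in which the items come first and have $B_t=\emptyset$.

We use the two-draw process of Section~\ref{sec:edge}, with each $a_{t,i}$ now a vector. The definitions of $X$, hybrids and views carry over, as does Lemma~\ref{lem:res}. For a view $h$ at time $t$, let
\[
p^h_u=\Prb_h\big(X(\sigma)\text{ covers }u\text{ by an edge of }B_1\cup\dots\cup B_{t-1}\big).
\]

\begin{algorithm2e}[t]
\DontPrintSemicolon
\caption{Matching with vertex arrivals}\label{alg:vertex}
Set $M=\emptyset$\;
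\For{each arriving vertex $t$}{
 Draw the hybrid $\tau^t$ and compute $X(\tau^t)$\;
 \If{$X(\tau^t)$ contains an edge $f=\{t,u\}\in B_t$ and $u$ is free in $M$}{
  Add $f$ to $M$ with probability $1/(2-p^h_u)$, where $h=\sigma_{\ge t}$\;
 }
}
\Return $M$
\end{algorithm2e}

Algorithm~\ref{alg:vertex} never has to compute $p^h_u$. To flip a coin of this bias, it replaces $\sigma_1,\dots,\sigma_{t-1}$ by new fair bits, uses the samples for $B_t,\dots,B_n$, and computes one maximum-weight matching. The following elementary Bernoulli factory does the rest.

\begin{lemma}\label{lem:coin}
A coin of bias $1/(2-p)$ can be simulated exactly with at most one flip, in expectation, of a coin of unknown bias $p$.
\end{lemma}
\begin{proof}
With probability $1/2$, output $1$. Otherwise flip the $p$-coin, output $0$ if it fails, and start over if it succeeds. The probability of output $1$ and the expected number of flips both solve $\gamma=\frac12+\frac p2\gamma$, so both equal $1/(2-p)\le1$.
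\end{proof}

\paragraph{Correctness and competitive analysis}
Vertex $t$ is free when it arrives, and at most one edge of $B_t$ is proposed. So $M$ is a matching.

\begin{lemma}\label{lem:vertex}
For every $f\in B_t$ and every view $h$ at time $t$, we have $\Prb_h(f\in M)=\frac12\Prb_h(f\in X(\tau^t))$.
\end{lemma}
\begin{proof}
We use induction on $t$. Let $f=\{t,u\}$. By the induction hypothesis and Lemma~\ref{lem:res}(ii), each edge $f'$ of an earlier batch satisfies $\Prb_h(f'\in M)=\frac12\Prb_h(f'\in X(\sigma))$. Hence $u$ is free just before time $t$ with probability $1-p^h_u/2$. By Lemma~\ref{lem:res}(i), this event is independent of the proposal. The claim follows from $(1-p^h_u/2)/(2-p^h_u)=1/2$.
\end{proof}

\begin{theorem}\label{thm:vertex}
For maximum-weight matching with vertex arrivals in a general graph, Algorithm~\ref{alg:vertex} satisfies $2\,\E[w(M)]=\E[\opt]$. It computes at most two maximum-weight matchings per vertex in expectation. No algorithm has a ratio below $2$, even with known distributions.
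\end{theorem}
\begin{proof}
The equality follows from Lemma~\ref{lem:vertex} by summing the rewards as in Lemma~\ref{lem:marg}. The running time follows from Lemma~\ref{lem:coin}.

For the lower bound we recall the classical example, with one item and two buyers. The first buyer has value $1$. The second has value $1/\varepsilon$ with probability $\varepsilon$, and $0$ otherwise. Every online algorithm earns at most $1$ in expectation, while $\E[\opt]=2-\varepsilon$.
\end{proof}

\section{XOS Combinatorial Auctions}\label{sec:xos}

There is a set $I$ of items, and buyers $1,\dots,n$ arrive in this order. Buyer $t$ reveals a valuation $r_t:2^I\to\mathbb R_{\ge0}$ drawn independently from $D_t$, and irrevocably receives a bundle $R_t$ of unallocated items. The algorithm has one sample valuation per buyer, and $\opt$ is the maximum welfare in hindsight. All valuations are \emph{XOS}, that is, maxima of nonnegative additive functions. So for each valuation $v$ and bundle $S$, there are numbers $b_j\ge0$ with
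\begin{equation}\label{eq:xos}
v(S)=\sum_{j\in S}b_j\qquad\text{and}\qquad v(R)\ge\sum_{j\in R}b_j\quad\text{for all }R\subseteq S.
\end{equation}

In the two-draw process, each $a_{t,i}$ is now a valuation. In place of $X(\tau)$ we use an optimal solution $z(\tau)$ of the configuration LP
\[
\max\sum_{t,S}a_{t,\tau_t}(S)\,z_{t,S}\quad\text{subject to}\quad
\sum_Sz_{t,S}=1\ \ \forall t,\qquad\sum_t\sum_{S\ni j}z_{t,S}\le1\ \ \forall j,\qquad z\ge0.
\]
Its value is at least the optimal welfare, and it can be solved in polynomial time with demand queries (see \cite{DNS}). We fix a deterministic solver that ignores the arrival order. Put $y_{t,j}(\tau)=\sum_{S\ni j}z_{t,S}(\tau)$ and, for a view $h$ at time $t$,
\[
p^h_j=\E\Big[\sum_{\ell<t}y_{\ell,j}(\sigma)\ \Big|\ \sigma_{\ge t}=h\Big]\le1.
\]

\begin{algorithm2e}[t]
\DontPrintSemicolon
\caption{XOS combinatorial auctions}\label{alg:xos}
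\For{each arriving buyer $t$}{
 Draw the hybrid $\tau^t$, and draw a bundle $S_t$ that equals $S$ with probability $z_{t,S}(\tau^t)$\;
 \For{each unallocated item $j\in S_t$}{
  Put $j$ in $R_t$ with probability $1/(2-p^h_j)$, where $h=\sigma_{\ge t}$\;
 }
}
\end{algorithm2e}

\paragraph{Correctness and competitive analysis}
Algorithm~\ref{alg:xos} hands out only unallocated items, so its output is feasible.

\begin{lemma}\label{lem:xos}
Given $\sigma_{\ge t}$ and $S_t$, each item of $S_t$ lies in $R_t$ with probability exactly $1/2$.
\end{lemma}
\begin{proof}
We use induction on $t$. For $\ell<t$, the induction hypothesis gives
\[
\Prb(j\in R_\ell\mid\sigma_{\ge\ell})=\tfrac12\E[y_{\ell,j}(\tau^\ell)\mid\sigma_{\ge\ell}].
\]
Apply Lemma~\ref{lem:res}(ii) and sum over $\ell$. In a view $h$ at time $t$, item $j$ is then unallocated with probability $1-p^h_j/2$. Given the view, $S_t$ depends only on new coins, so it is independent of this event. Multiplying by $1/(2-p^h_j)$ gives $1/2$.
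\end{proof}

\begin{theorem}\label{thm:xos}
For XOS buyers, Algorithm~\ref{alg:xos} satisfies $2\,\E[\sum_tr_t(R_t)]\ge\E[\opt]$, and the factor $2$ is optimal. With demand queries, it runs in expected polynomial time.
\end{theorem}
\begin{proof}
Condition on $\sigma_{\ge t}$ and $S_t$, and apply \eqref{eq:xos} to $r_t$ and $S_t$. By Lemma~\ref{lem:xos}, the conditional expectation of $r_t(R_t)$ is at least $r_t(S_t)/2$. Now apply Lemma~\ref{lem:res}(ii), from time $t$ to time $n+1$, with $Z=r_t(R_t)$ and
\[
\varphi(\tau)=\tfrac12\sum_Sa_{t,\tau_t}(S)\,z_{t,S}(\tau).
\]
Summing over $t$ shows that the expected welfare is at least half the expected LP value at $\sigma$, and hence at least $\E[\opt]/2$. The example in Theorem~\ref{thm:vertex} shows optimality.

To flip a coin of bias $p^h_j$, solve the LP at a vector $\tau$ that equals $\sigma$ from coordinate $t$ onwards and consists of new fair bits before it. Then output $1$ with probability $\sum_{\ell<t}y_{\ell,j}(\tau)$. By Lemma~\ref{lem:coin}, each buyer costs at most $|I|+1$ LP solutions in expectation.
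\end{proof}

\section{From Matchings to Matchoids}\label{sec:matchoid}

A \emph{$k$-matchoid} on $\{e_1,\dots,e_n\}$ consists of matroids on subsets $E_1,E_2,\dots$ of the elements, with each element in at most $k$ of these subsets. A set $A$ is feasible if $A\cap E_j$ is independent in the $j$th matroid for every $j$. Elements arrive with independent rewards, as in Section~\ref{sec:edge}, and $X(\tau)$ is now a maximum-weight feasible set. We delete all elements that are infeasible on their own.

We assume that each matroid is representable over some field. It is then representable over a finite field \cite{Rado}, so we identify the elements of $E_j$ with nonzero vectors of a finite vector space $W_j$. When $j$ is understood, $\spn A$ denotes the span of $A\cap E_j$.

Put $c=1/(k+1)$, and let $A_t$ be the set accepted before time $t$. For a view $h$ at time $t$ and a subspace $U\subseteq W_j$, let $y^h(U)$ be the sum of $\Prb_h(e_\ell\in X(\sigma))$ over those $\ell\ge t$ for which $e_\ell\in E_j$ lies in $U$. We replace the load bound by the following invariant, for all $j$, $U$ and $h$:
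\begin{equation}\label{eq:inv}
\slack^h(U):=c\dim U-c\,y^h(U)-\E\big[\dim(\spn{A_t}\cap U)\ \big|\ \sigma_{\ge t}=h\big]\ge0.
\end{equation}
Bounding expected intersection dimensions, and uncrossing the resulting constraints, is an idea from work on the secretary problem for linear matroids \cite{ABH,BDLSV}. The term $y^h(U)$ reserves room for future elements. The invariant holds at time $1$, because $A_1=\emptyset$ and $X(\sigma)$ is feasible.

Fix a view $h$ at time $t+1$, and put $e=e_t$. For each parent $g$ of $h$, let $\nu_g$ be the distribution of $A_t$ under $\Prb_g$, and let $\alpha^g=\Prb_g(e\in X(\sigma))$. A \emph{plan} assigns to each parent a nonnegative measure $\mu_g\le\nu_g$ of total mass $c$, supported on sets $A$ for which $A\cup\{e\}$ is feasible. To follow a plan, the algorithm accepts a proposed $e$ with probability $\mu_g(A_t)/\nu_g(A_t)$, where $g=\sigma_{\ge t}$.

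\begin{lemma}\label{lem:plan}
If \eqref{eq:inv} holds at both parents of $h$, then some plan makes it hold at $h$.
\end{lemma}
\begin{proof}
If $e\notin E_j$, then each slack in $W_j$ at $h$ is the average of the slacks at the parents. So we consider only the at most $k$ indices $j$ with $e\in E_j$. For a subspace $U\subseteq W_j$, let $\mathcal B_U=\{A:e\in\spn A+U\}$. When $e\notin\spn A$, adding $e$ to $A$ raises $\dim(\spn A\cap U)$ by $\one[A\in\mathcal B_U]$. Under $\Prb_g$, the element $e$ is proposed with probability $\alpha^{\bar g}$, independently of $A_t$. Hence every plan satisfies
\begin{equation}\label{eq:slack}
2\slack^h(U)=\sum_g\Big(\slack^g(U)+c\,\alpha^g\one[e\in U]-\alpha^{\bar g}\mu_g(\mathcal B_U)\Big).
\end{equation}
If $e\in U$, then $\mu_g(\mathcal B_U)=c$. The last two terms cancel in the sum over $g$, so $\slack^h(U)\ge0$.

\emph{Step 1: chains.} Suppose we are given a chain of subspaces in each $W_j$. We construct a plan that satisfies \eqref{eq:inv} on these chains. We may assume that each chain contains $\{0\}$.

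Fix a parent $g$. For $e\notin U$, put $U'=U+\spn{\{e\}}$. Then
\[
\dim(\spn A\cap U')-\dim(\spn A\cap U)=\one[A\in\mathcal B_U].
\]
Since $\slack^g(U')\ge0$ and $y^g(U')\ge y^g(U)$, it follows that
\[
\nu_g(\mathcal B_U)\le c+\slack^g(U).
\]
Along the $j$th chain, the families $\mathcal B_U$ are nested. List the sets $A$ in the order in which they enter these families, with those that never enter at the end. Let $\beta_j\le\nu_g$ consist of the first $c$ units of mass in this list. For each $U$ in the chain with $e\notin U$,
\[
(\nu_g-\beta_j)(\mathcal B_U)=\big(\nu_g(\mathcal B_U)-c\big)^+\le\slack^g(U).
\]
The measure $\nu_g-\max_j\beta_j$ has mass at least $1-kc=c$. Let $\mu_g$ be any part of it of mass $c$. Then $\mu_g(\mathcal B_U)\le\slack^g(U)$ for all these $U$. Taking $U=\{0\}$, whose slack is $0$, shows that $\mu_g$ is supported on sets to which $e$ can be added. So we have a plan, and \eqref{eq:slack} gives $\slack^h(U)\ge0$ on the chains.

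\emph{Step 2: uncrossing.} The plans form a compact convex set, which is nonempty by Step 1, and $\slack^h(U)$ is affine in the plan. By the minimax theorem, it suffices to show that
\[
\min_\lambda\ \max_{\text{plans}}\ \sum_{j,U}\lambda_{j,U}\slack^h(U)\ge0,
\]
where $\lambda$ ranges over the probability distributions on pairs $(j,U)$.

The functions $U\mapsto\dim(\spn A\cap U)$ and $U\mapsto y^h(U)$ are supermodular, and $\dim U$ is modular. So every plan satisfies
\[
\slack^h(U\cap V)+\slack^h(U+V)\le\slack^h(U)+\slack^h(V).
\]
Among the minimizers $\lambda$, choose one that maximizes $\sum\lambda_{j,U}(\dim U)^2$. Suppose that incomparable subspaces $U,V$ of the same $W_j$ both have positive weight. Moving equal amounts of weight from them to $U\cap V$ and $U+V$ gives another minimizer with a larger sum, a contradiction. So $\lambda$ is supported on one chain for each $j$, and Step 1 supplies a plan of nonnegative value.
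\end{proof}

\begin{theorem}\label{thm:matchoid}
For every $k$-matchoid whose matroids are representable, there is a $(k+1)$-competitive SSPI.
\end{theorem}
\begin{proof}
At time $t$, the algorithm knows the pairs of $e_1,\dots,e_t$ and the samples of the later elements. These determine $\nu_g$ and $y^g$ for both parents of the view $h=\sigma_{\ge t+1}$. The algorithm follows the lexicographically first plan that satisfies \eqref{eq:inv} at $h$. Such a plan exists by Lemma~\ref{lem:plan} and induction, and its choice does not depend on $\sigma_1,\dots,\sigma_t$.

The accepted set stays feasible. Since each $\mu_g$ has mass $c$, Lemma~\ref{lem:res}(i) gives
\[
\Prb(e_t\text{ is accepted}\mid\sigma_{\ge t})=c\,\Prb(e_t\in X(\tau^t)\mid\sigma_{\ge t}).
\]
Summing the rewards as in Lemma~\ref{lem:marg} shows that the expected reward is $c\,\E[\opt]$.
\end{proof}

\end{document}
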